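\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\g}{\mathbf{g}}

\title{Sharp bounds for extending contractions in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $C<1$, we show that $C$-Lipschitz maps from subsets of a complete manifold of curvature $\geq -1$ to a complete CAT($-1$) space have $\sqrt{C}$-Lipschitz extensions, proving two conjectures of Gu\'eritaud. The result holds equivariantly, and $\sqrt C$ is then optimal for every $C$. Without a group action, the optimal constant is of order $C^{2/3}$.
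\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Lipschitz extension problem}
For metric spaces $X,Y$ and $C>0$, let $\LL_{X,Y}(C)$ be the infimum of all $C'$ such that every $C$-Lipschitz map from a subset of $X$ to $Y$ extends to a $C'$-Lipschitz map $X\to Y$. Between Euclidean spaces, $\LL_{X,Y}(C)=C$ by Kirszbraun's theorem~\cite{k}. If $X,Y$ are Hadamard manifolds with $\kappa_X\geq -1\geq\kappa_Y$, the same equality holds for $C\geq1$, by work of Valentine~\cite{v} and Lang--Schroeder~\cite{las}. It fails for $C<1$, where the best general result known to us is the following.

\begin{theoremA}[Gu\'eritaud~\cite{gu}]
Given $C<1$, $K\leq-1$ and $m\in\mathbb N$, some $C'<1$ bounds $\LL_{X,Y}(C)$ for all Hadamard manifolds $X,Y$ of dimension at most $m$ with $\kappa_X\geq-1\geq\kappa_Y\geq K$.
\end{theoremA}

The gap $1-C'$ obtained there is exponentially small in $(1-C)^{-2}$. Two conjectures are made in~\cite[\S3]{gu}. The first is that $C'$ can be chosen independently of $K$ and $m$, also for equivariant maps. The second is that $\LL_{X,Y}(C)\leq C^\alpha$ for a universal $\alpha\in(0,1)$. For $X=Y=\HH^n$ and a geometrically finite action on $X$, equivariant extension was studied by Gu\'eritaud and Kassel~\cite[Th.~1.6]{guk}, who asked for a bound $C'<1$ depending only on~$C$. For small $C$, Lang, Pavlovi\'c and Schroeder~\cite{lps} bound $\LL_{X,Y}(C)/C$ when, for instance, $Y$ has fixed dimension and pinched curvature.

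\subsubsection*{Main results}
Throughout, \emph{$X$ is a complete connected Riemannian manifold with $\kappa_X\geq-1$, and $Y$ is a complete $\mathrm{CAT}(-1)$ space}. Our first theorem proves both conjectures.

\begin{theorem}\label{main}
Let $0<C\leq1$, and let a group $\Gamma$ act isometrically on $X$ and on $Y$. Every equivariant $C$-Lipschitz map from a nonempty invariant subset of $X$ to $Y$ has an equivariant $\sqrt C$-Lipschitz extension to $X$. In particular,
$$\LL_{X,Y}(C)\leq\sqrt C.$$
In the equivariant statement, $\sqrt C$ cannot be lowered for any $C<1$, even if one considers only $X=Y=\HH^N$ (with $N$ arbitrary) and free groups acting convex cocompactly on $X$.
\end{theorem}

When there is no group, one can do better for small $C$, and we find the exact order of magnitude.

\begin{theorem}\label{small}
For all $0<C<1$ one has
$$\LL_{X,Y}(C)\leq 4\,C^{2/3}.$$
Conversely, for each such $C$ there are a Hadamard manifold $X$ with $\kappa_X\geq-1$ and an integer $n$ such that $\LL_{X,\HH^n}(C)\geq10^{-3}\,C^{2/3}$.
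\end{theorem}

Thus the linear bound of~\cite{lps} has no dimension-free version, and the second conjecture fails for every $\alpha>2/3$.

\subsection*{About the method}
Extending one point at a time requires a condition that survives each step. The $C$-Lipschitz condition does not, but the weaker condition
\begin{equation}\label{modulus}
\cosh d(f(x),f(x'))\leq\big(\cosh d(x,x')\big)^C
\end{equation}
does. It allows stretching by about $C$ at large scales and by $\sqrt C$ at small scales. Our choice of~\eqref{modulus} comes from Monod and Py~\cite{mp}, who showed that infinite-dimensional hyperbolic space has self-embeddings achieving equality in it. The extension of H\"older maps by means of quadratic inequalities goes back to Minty~\cite{mi}.

For the upper bound in Theorem~\ref{small}, we first build a discontinuous extension, whose jumps we damp by pushing it towards a point at infinity of $Y$. A localized one-point extension argument then removes the jumps.

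The lower bound rests on Ball's Markov type inequality~\cite{ba}, played against a snowflake map; see~\cite{la,nr} for related obstructions with other source spaces. The main task is to find a Hadamard manifold of bounded curvature in which a random walk on a finite graph keeps linear speed for a long time. We build it as an iterated warped product.

\subsubsection*{Plan}
Section~\ref{secineq} collects comparison inequalities. Theorem~\ref{main} is proved in~\S\ref{secmain}, and the two halves of Theorem~\ref{small} in \S\ref{secupper} and~\S\ref{seclower}. Section~\ref{seconc} states what remains open.

\subsection*{Notation}
We write $d$ for all distances and $\kappa$ for sectional curvature. The geodesic from $y$ to $y'$ in $Y$ is $[y,y']$. By \emph{weights} on a set $I$ we mean a finitely supported family $(\lambda_i)_{i\in I}$ of nonnegative reals with sum~$1$. We refer to~\cite{bh} for basic facts on CAT($\kappa$) spaces.

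\section{Comparison inequalities}\label{secineq}

The function $t\mapsto\log\cosh t$ is convex. The function $t\mapsto\log\cosh\sqrt t$ is concave on $\R^+$, since $\tanh(t)/t$ decreases. Both vanish at $0$, so for $0<C\leq 1$ and $t\geq0$,
\begin{equation}\label{sandwich}
\cosh(Ct)\leq(\cosh t)^C\leq\cosh(\sqrt C\,t).
\end{equation}
Set $\KK(x,x'):=(\cosh d(x,x'))^C$. The lower curvature bound on $X$ is used only through the next lemma.

\begin{lemma}\label{source}
For all points $\xi,x_i\in X$ and all weights $(\lambda_i)$,
\begin{align*}
\mathrm{(a)}&&\sum_{i,j}\lambda_i\lambda_j\,\KK(x_i,x_j)&\leq\Big(\sum_i\lambda_i\,\KK(\xi,x_i)\Big)^2,\\
\mathrm{(b)}&&\sum_{i,j}\lambda_i\lambda_j\log\cosh d(x_i,x_j)&\leq2\sum_i\lambda_i\log\cosh d(\xi,x_i).
\end{align*}
\end{lemma}

\begin{proof}
Let $\ell_i=d(\xi,x_i)$, and let $v_i\in \mathrm T_\xi X$ have norm $\tanh\ell_i$ and point along a minimizing geodesic to $x_i$. Toponogov's hinge comparison reads
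$$\cosh d(x_i,x_j)\leq\cosh\ell_i\,\cosh\ell_j\,\big(1-\langle v_i,v_j\rangle\big).$$
Since $(1-z)^C\leq1-Cz$ for $z<1$, the left side of (a) is at most its right side minus $C\|\sum_i\lambda_i\KK(\xi,x_i)v_i\|^2$. Since $\log(1-z)\leq-z$, the left side of (b) is at most its right side minus $\|\sum_i\lambda_iv_i\|^2$.
\end{proof}

In $Y$, let $w$ be any point and let $y_s\in[y,y']$ lie at distance $s$ from $y$, where $D=d(y,y')>0$. Comparison with $\HH^2$ and with $\R^2$ gives
\begin{align}
\cosh d(y_s,w)&\leq\tfrac{\sinh(D-s)}{\sinh D}\cosh d(y,w)+\tfrac{\sinh s}{\sinh D}\cosh d(y',w),\label{cat1}\\
d(y_s,w)^2&\leq\tfrac{D-s}{D}\,d(y,w)^2+\tfrac sD\,d(y',w)^2-s(D-s).\label{cat0}
\end{align}
We also use the Helly property of complete CAT(0) spaces \cite[App.~B]{akp}: \emph{a family of closed, bounded, convex sets has a common point if all its finite subfamilies do.} In particular, a lower semicontinuous convex function $Y\to\R^+$ with bounded sublevel sets attains its minimum.

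The following lemma is extracted from the proof of the ``finite$+$one lemma'' of Alexander, Kapovitch and Petrunin~\cite{akp}.

\begin{lemma}\label{target}
Let $(y_i)_{i\in I}$ be points of $Y$ and $(a_i)_{i\in I}$ nonnegative reals.
\begin{itemize}
\item[(a)] If $\sum_{i,j}\lambda_i\lambda_j\cosh d(y_i,y_j)\leq(\sum_i\lambda_ia_i)^2$ for all weights, then some $\eta\in Y$ satisfies $\cosh d(\eta,y_i)\leq a_i$ for all $i$.
\item[(b)] If $\sum_{i,j}\lambda_i\lambda_j\,d(y_i,y_j)^2\leq2\sum_i\lambda_ia_i$ for all weights, then some $\eta\in Y$ satisfies $d(\eta,y_i)^2\leq a_i$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi_i$ be the convex function $\cosh d(\cdot,y_i)$ in case (a), and $d(\cdot,y_i)^2$ in case (b). Suppose the conclusion fails. By the Helly property there are $\delta>0$ and a finite $J\subset I$ such that $(a_i+\delta)_{i\in J}$ lies outside the set
$$\{z\in\R^J:\ \text{some }y\in Y\text{ has }\varphi_i(y)\leq z_i\text{ for all }i\in J\}.$$
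This set is convex and stable under increasing the coordinates. A separating hyperplane therefore provides weights such that $h:=\sum_i\lambda_i\varphi_i$ exceeds $\sum_i\lambda_ia_i$ everywhere.

Let $y$ minimize $h$. Average~\eqref{cat1} or~\eqref{cat0} over $w=y_i$ with weights $\lambda_i$, use $h(y_s)\geq h(y)$, and let $s\to0$. For all $y'\in Y$ we obtain
$$\mathrm{(a)}\ \ h(y')\geq h(y)\cosh d(y,y'),\qquad\mathrm{(b)}\ \ h(y')\geq h(y)+d(y,y')^2.$$
Averaging over $y'=y_j$, we see that the double sum in the hypothesis is at least $h(y)^2$ in case (a), and at least $2h(y)$ in case (b). Hence $h(y)\leq\sum_i\lambda_ia_i$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

\subsection{One-orbit extension}

\begin{lemma}\label{orbit}
Let $Z\subset X$ be nonempty and invariant, and let $\xi\in X\smallsetminus Z$. Any equivariant map $F:Z\to Y$ satisfying~\eqref{modulus} has an equivariant extension to $Z\cup\Gamma\xi$ satisfying~\eqref{modulus}.
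\end{lemma}

\begin{proof}
For $y\in Y$, put
$$\Phi(y):=\max\Big\{\sup_{z\in Z}\frac{\cosh d(y,F(z))}{\KK(\xi,z)},\ \sup_{\gamma\in\Gamma}\frac{\cosh d(y,\gamma y)}{\KK(\xi,\gamma\xi)}\Big\}\geq1.$$
Fix $z_0\in Z$. From $\cosh(a+b)\leq e^b\cosh a$ and~\eqref{modulus} we get
$$\Phi(y)\leq e^{2d(y,F(z_0))+2d(\xi,z_0)}<\infty.$$
Moreover $\Phi$ is convex and lower semicontinuous, with bounded sublevel sets. Let $M=\Phi(\eta)$ be its minimum. It suffices to show that $M=1$: then the stabilizer of $\xi$ fixes $\eta$, and $\gamma\xi\mapsto\gamma\eta$ is the required extension.

Let $(x_i,y_i)$ run over the pairs $(z,F(z))$ for $z\in Z$ and $(\gamma\xi,\gamma\eta)$ for $\gamma\in\Gamma$. By equivariance, $\cosh d(y_i,y_j)\leq M\,\KK(x_i,x_j)$ for all $i,j$. Lemmas~\ref{source}(a) and~\ref{target}(a) yield a point $\eta'$ such that
$$\cosh d(\eta',y_i)\leq\sqrt M\,\KK(\xi,x_i)\quad\text{for all }i.$$
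In particular $\cosh d(\eta',\gamma\eta)\leq\sqrt M\,\KK(\xi,\gamma\xi)$. Applying this to $\gamma^{-1}$ gives the same bound for $\cosh d(\eta,\gamma\eta')$.

Let $(\eta_t)_{0\leq t\leq1}$ parametrize $[\eta,\eta']$ at constant speed. Since $\cosh d$ is convex in each variable,
$$\Phi(\eta_t)\leq\max\big\{(1-t)M+t\sqrt M,\ (1-t)^2M+2t(1-t)\sqrt M+t^2\Phi(\eta')\big\}.$$
If $M>1$, the right side is less than $M$ for small $t>0$, contradicting minimality.
\end{proof}

\subsection{Extension to all of $X$}
An equivariant $C$-Lipschitz map satisfies~\eqref{modulus}, by the first inequality in~\eqref{sandwich}. By Zorn's lemma it has a maximal equivariant extension subject to~\eqref{modulus}. This extension is defined on all of $X$ by Lemma~\ref{orbit}, and it is $\sqrt C$-Lipschitz by the second inequality in~\eqref{sandwich}.

\subsection{Optimality}
We use finite-dimensional approximations of the embeddings of trees into $\HH^\infty$ due to Burger, Iozzi and Monod~\cite{bim}.

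Let $0<C'<\sqrt C<1$, and write $\Lambda_\ell:=\log\cosh\ell$. Since $\Lambda_\ell\sim\ell^2/2$ near $0$, we can fix $\ell,\ell'>0$ with
\begin{equation}\label{ells}
\ell'>C'\ell\quad\text{and}\quad\Lambda_{\ell'}<C\Lambda_\ell.
\end{equation}
Take a finite connected $k$-regular graph of girth $>D$, with $k$ and $D$ large; such graphs exist by~\cite{es}. Orient its edges $e_1,\dots,e_N$, and let $\Gamma$ be its fundamental group at some base vertex.

View $\HH^N$ as $\{p\in\R^{N+1}:p_0^2-\sum_{i\geq1}p_i^2=1,\ p_0>0\}$, with origin $o=(1,0,\dots,0)$. Let $\tau_i^\ell$ be the isometry that changes only $p_0$ and $p_i$, by
$$(p_0,p_i)\mapsto(p_0\cosh\ell+p_i\sinh\ell,\ p_0\sinh\ell+p_i\cosh\ell).$$
To an edge path $c=e_{i_1}^{\pm}\cdots e_{i_n}^{\pm}$ we associate $g_\ell(c):=\tau_{i_1}^{\pm\ell}\cdots\tau_{i_n}^{\pm\ell}$. Let $\Gamma$ act on $X=\HH^N$ through $g_\ell$, and on $Y=\HH^N$ through $g_{\ell'}$.

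\smallskip
\noindent$\bullet$ \emph{The orbit map is $C$-Lipschitz.} Let $0<\delta<\Lambda_\ell$. We claim that if $D$ is large in terms of $\ell$ and $\delta$, then every reduced path $c$ of length $n$ satisfies
\begin{equation}\label{speed}
n(\Lambda_\ell-\delta)\leq\log\cosh d(o,g_\ell(c)o)\leq n(\Lambda_\ell+\delta).
\end{equation}
Apply the factors of $g_\ell(c)$ to $o$ one after another. We show by induction that each step multiplies $p_0=\cosh d(o,p)$ by a number in $[e^{\Lambda_\ell-\delta},e^{\Lambda_\ell+\delta}]$. For a step $\tau_i^{\pm\ell}$ this number is $\cosh\ell\pm(p_i/p_0)\sinh\ell$. By the girth assumption, either $p_i$ is still $0$, or it has not changed during the last $D$ steps. Since $|p_i|\leq p_0$ at all times, the induction hypothesis gives $|p_i|/p_0\leq e^{-D(\Lambda_\ell-\delta)}$. This proves the claim for large $D$. The same holds for $\ell'$.

By~\eqref{speed}, the orbit map $\Gamma\to X$ is an injective quasi-isometric embedding, so the action on $X$ is convex cocompact. Define $f(g_\ell(\gamma)o):=g_{\ell'}(\gamma)o$ for $\gamma\in\Gamma$. Nontrivial reduced loops have length $>D$, and $t-\log2\leq\log\cosh t\leq t$. Hence
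$$\Lip(f)\leq\frac{\Lambda_{\ell'}+\delta+(\log2)/D}{\Lambda_\ell-\delta},$$
which by~\eqref{ells} is at most $C$ for $\delta$ small and $D$ large.

\smallskip
\noindent$\bullet$ \emph{No equivariant map $F:X\to Y$ is $C'$-Lipschitz.} Suppose $F$ is such a map. For a path $c$ from the base vertex to a vertex $v$, the point $p^v:=g_{\ell'}(c)^{-1}F(g_\ell(c)o)$ depends only on $v$. If $e_i$ goes from $v$ to $w$, then
$$d(p^v,\tau_i^{\ell'}p^w)\leq C'\ell.$$
For this edge set $a_i=p^v_i/p^v_0$ and $b_i=p^w_i/p^w_0$. Each of the $2N/k$ vertices contributes at most $1$ to $\sum_i(a_i^2+b_i^2)$, so some edge has $a_i^2+b_i^2\leq2/k$. Direct computation gives
$$\cosh d(p^v,\tau_i^{\ell'}p^w)=\cosh d(p^v,p^w)+p^v_0p^w_0\big[(\cosh\ell'-1)(1-a_ib_i)+(b_i-a_i)\sinh\ell'\big].$$
The bracket is at least $(\cosh\ell'-1)(1-1/k)-2\sinh(\ell')/\sqrt k$. By~\eqref{ells}, this exceeds $\cosh(C'\ell)-1$ when $k$ is large. As $p_0^vp_0^w\geq1$, we reach a contradiction. Theorem~\ref{main} is proved. \qed

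\section{Proof of Theorem~\ref{small}: upper bound}\label{secupper}

Let $f:X'\to Y$ be $C$-Lipschitz. We may assume that $X'\subset X$ is closed and nonempty. If $C\geq4^{-6}$ then $\sqrt C\leq4C^{2/3}$ and Theorem~\ref{main} applies. So assume $C<4^{-6}$, and set
\begin{equation}\label{consts}
r:=C^{-2/3}>256,\qquad\sigma:=C+1/r,\qquad B:=2Cr\,e^{Cr}.
\end{equation}
Note that $Cr=C^{1/3}<1/16$.

\subsection{Pushing towards infinity}
Glue a ray to $Y$ at some point $y_*$. The resulting space is complete and CAT($-1$), and retracts onto $Y$ by a $1$-Lipschitz map. It is therefore enough to extend $f$ with values in this space, which we again call $Y$.

Define the height $b:Y\to\R$ to be $d(y_*,\cdot)$ on the ray and $-d(y_*,\cdot)$ elsewhere. It is $1$-Lipschitz. Let $\pi_s(y)$ be the point reached from $y$ by travelling a distance $s\geq0$ towards the end of the ray, so that $b(\pi_s(y))=b(y)+s$. Put
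$$\Delta(y,w):=2\cosh d(y,w)-2\cosh\big(b(y)-b(w)\big)\geq0.$$
Since $2\cosh t-t^2$ increases on $\R^+$ and $2\cosh t-2\leq t^2e^t$, we have
\begin{equation}\label{delta}
d(y,w)^2-(b(y)-b(w))^2\leq\Delta(y,w)\leq d(y,w)^2e^{d(y,w)}.
\end{equation}
Letting $y'$ tend to the end of the ray in~\eqref{cat1} gives
$$\cosh d(\pi_s(y),w)\leq e^{-s}\cosh d(y,w)+e^{b(y)-b(w)}\sinh s.$$
Subtracting the identity $\cosh(t+s)=e^{-s}\cosh t+e^t\sinh s$ at $t=b(y)-b(w)$, we find
\begin{equation}\label{damp}
\Delta(\pi_s(y),w)\leq e^{-s}\Delta(y,w).
\end{equation}

\subsection{A coarse extension}
McShane's formula~\cite{mc}
$$u(x):=\min_{z\in X'}\big(b(f(z))+\sigma\,d(x,z)\big)$$
defines a $\sigma$-Lipschitz function on $X$. The minimum is attained because $X$ is proper and $\sigma>C$. Choose a minimizer $\bar x$, and set
$$h(x):=d(x,\bar x),\qquad G(x):=\pi_{\sigma h(x)}(f(\bar x)).$$
Then $b\circ G=u$. For any $z\in X'$ we have $b(f(\bar x))\geq b(f(z))-C(d(x,z)+h(x))$, so the minimality of $\bar x$ gives
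\begin{equation}\label{hbound}
h(x)\leq\frac{\sigma+C}{\sigma-C}\,d(x,z)\leq2\,d(x,z).
\end{equation}
In particular $h=0$ and $G=f$ on $X'$. Finally, define
$$\Psi(x,x'):=2\,(u(x)-u(x'))^2+6B^2\,\frac{\log\cosh d(x,x')}{\log\cosh r}.$$

\begin{lemma}\label{coarse}
Let $x,x'\in X$ with $d(x,x')\leq2r$. Then
\begin{equation}\label{jump}
d(G(x),G(x'))^2\leq(u(x)-u(x'))^2+B^2.
\end{equation}
If $x'\in X'$, then also $d(G(x),G(x'))^2\leq\Psi(x,x')$.
\end{lemma}

\begin{proof}
Write $\ell=d(x,x')$ and $S=h(x)+h(x')$, so that $d(f(\bar x),f(\bar x'))\leq C(\ell+S)$. Using~\eqref{delta}, and~\eqref{damp} in each variable, we get
\begin{align*}
d(G(x),G(x'))^2-(u(x)-u(x'))^2&\leq e^{-\sigma S}\,C^2(\ell+S)^2e^{C(\ell+S)}\\
&\leq\frac{B^2}{4r^2}\,(\ell+S)^2e^{-S/r}.
\end{align*}
Since $\ell+S\leq2r+S\leq2re^{S/2r}$, this proves~\eqref{jump}.

If $x'\in X'$, then $S\leq2\ell$ by~\eqref{hbound}, and the last line is at most $\frac94B^2\ell^2/r^2$. On the other hand, the convexity and concavity recalled in~\S\ref{secineq} give
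$$\frac{\log\cosh\ell}{\ell^2}\geq\frac{\log\cosh2r}{4r^2}\geq\frac{\log\cosh r}{2r^2}\qquad(0<\ell\leq 2r).$$
So the second term of $\Psi(x,x')$ is at least $3B^2\ell^2/r^2$.
\end{proof}

\subsection{Removing the jumps}
Call an extension $F:Z\to Y$ of $f$ \emph{good} if
\begin{equation}\label{good}
\begin{array}{ll}
d(F(z),F(x))^2\leq\Psi(z,x)&\text{for }z,x\in Z\text{ with }d(z,x)\leq2r,\\[3pt]
d(F(z),G(x))^2\leq\Psi(z,x)+B^2/2&\text{for }z\in Z,\ x\in X\text{ with }d(z,x)\leq2r.
\end{array}
\end{equation}
By Lemma~\ref{coarse}, $f$ itself is good. Let $F:Z\to Y$ be a maximal good extension, and suppose that there exists $\xi\in X\smallsetminus Z$.

Let $(x_i,y_i,\beta_i)$ run over the triples $(x,G(x),B^2/2)$ for $x\in X$ and $(x,F(x),0)$ for $x\in Z$, subject in both cases to $d(\xi,x)\leq r$. By~\eqref{jump} and~\eqref{good},
$$d(y_i,y_j)^2\leq\Psi(x_i,x_j)+\beta_i+\beta_j.$$
For any weights we have $\sum_{i,j}\lambda_i\lambda_j\Psi(x_i,x_j)\leq2\sum_i\lambda_i\Psi(\xi,x_i)$. Indeed, this is elementary for the first term of $\Psi$, and it is Lemma~\ref{source}(b) for the second. Lemma~\ref{target}(b) now provides $\eta\in Y$ with
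$$d(\eta,y_i)^2\leq\Psi(\xi,x_i)+\beta_i\quad\text{for all }i.$$
Thus $\xi\mapsto\eta$ meets the requirements~\eqref{good} against all points within distance $r$ of $\xi$. In particular $d(\eta,G(\xi))\leq B/\sqrt2$.

The remaining requirements hold automatically. Suppose $r<d(\xi,x)\leq2r$, and let $y$ be $G(x)$ or, if $x\in Z$, $F(x)$. Then $d(y,G(x))\leq B/\sqrt2$, so
\begin{align*}
d(\eta,y)^2&\leq2\,d(G(\xi),G(x))^2+4B^2\\
&\leq2\,(u(\xi)-u(x))^2+6B^2&\text{by~\eqref{jump}}\\
&\leq\Psi(\xi,x).
\end{align*}
This contradicts maximality, so $Z=X$.

The space $X$ is geodesic, so $\Lip(F)$ can be estimated on pairs at distance $\leq2r$. Using $\log\cosh t\leq t^2/2$, $\log\cosh r\geq r-1$ and~\eqref{consts}, we conclude that
$$\Lip(F)^2\leq2\sigma^2+\frac{3B^2}{r-1}\leq\Big(2\big(\tfrac{17}{16}\big)^2+12\,e^{1/8}\,\tfrac{256}{255}\Big)C^{4/3}<16\,C^{4/3}.\qquad\qed$$

\section{Proof of Theorem~\ref{small}: lower bound}\label{seclower}

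\subsection{Warped products}
Fix $H\geq5$ and put $\varepsilon:=1/(4H)\leq1/20$. Call a manifold $M=\R\times\R^j$ \emph{admissible} if it carries a complete smooth metric $\g=\mathrm ds^2+\g_s$, where $s$ is the first coordinate and the $\g_s$ are metrics on $\R^j$, such that
$$-4\leq\kappa_M\leq0\qquad\text{and}\qquad\varepsilon\,(\g-\mathrm ds^2)\leq\Hess s\leq2\,\g.$$
Then $M$ is a Hadamard manifold, and the \emph{vertical lines} $\R\times\{\mathrm{pt}\}$ are geodesics. Let $\rho_p$ denote the distance to the vertical line through $p$. Since $\partial_s\g_s=2\Hess s\geq0$, downward translations are $1$-Lipschitz; hence $\partial_s\rho_p\geq0$.

The next lemma adds one dimension to $M$. Near each of several prescribed vertical lines, the new direction is warped as in $\HH^2$. We gain room for the necessary cutoffs from the strict convexity of the level sets of $s$, in the spirit of Anderson's construction of convex sets~\cite{an}.

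\begin{lemma}\label{warp}
There exists $R=R(H)$ with the following property. Let $M$ be admissible, and let $P\subset\{s=0\}$ be a finite set with mutual distances $>2R$. Then there is a smooth $\varphi:M\to\R$ such that $(M\times\R,\ \g+e^{2\varphi}\mathrm dt^2)$ is admissible and, for each $p\in P$,
\begin{equation}\label{well}
e^\varphi=e^{2\varepsilon s}\cosh\rho_p\quad\text{on }\{|s|\leq H,\ \rho_p\leq H\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta:=\varepsilon^4/30$. Choose a smooth, compactly supported $\chi:\R\to[0,1]$, equal to $1$ on $[-H,H]$, with $|\chi'|\leq\delta$. Put
$$W(\rho):=\int_\rho^\infty\chi(z)\tanh z\,\mathrm dz,\qquad A:=W(0).$$
Choose a second such function $\theta$, with $|\theta'|,|\theta''|\leq\delta/(1+A)$. Take $R$ such that $\chi$ and $\theta$ are supported in $[-R/3,R/3]$, and define
$$\varphi:=2\varepsilon s+A-\sum_{p\in P}\theta(s)\,W(\rho_p).$$
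The term indexed by $p$ is supported in the closed $R$-ball about $p$, and these balls are disjoint. Since $A-W(\rho)=\log\cosh\rho$ for $\rho\leq H$, the function $\varphi$ is smooth and satisfies~\eqref{well}.

Near any point we can write $\varphi=2\varepsilon s+A+\theta(s)\beta$, where $\beta$ is $0$ or $-W(\rho)$ with $\rho=\rho_p$. We have $|\beta|\leq A$, $\|\mathrm d\beta\|\leq1$ and $\partial_s\beta\geq0$. Off the vertical line, $\rho$ is convex, and is bounded above by the distance to any one point of the line. Hessian comparison thus gives $0\leq\Hess\rho\leq2\coth(2\rho)\,(\g-\mathrm d\rho^2)$. Since $-\delta\leq-W''\leq1$ and $0\leq-W'(\rho)\leq\tanh\rho$, it follows that
$$-\delta\,\g\leq\Hess\beta\leq2\,\g.$$
Set $\mu:=2\varepsilon+\theta'\beta\in[\varepsilon,3\varepsilon]$. Then $\mathrm d\varphi=\mu\,\mathrm ds+\theta\,\mathrm d\beta$, so
\begin{equation}\label{dphi}
\partial_s\varphi\geq\varepsilon\quad\text{and}\quad\|\mathrm d\varphi\|\leq1+3\varepsilon\leq2.
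\end{equation}
Next,
$$\Hess\varphi=\mu\Hess s+\theta\Hess\beta+\big[\theta''\beta\,\mathrm ds^2+\theta'(\mathrm ds\otimes\mathrm d\beta+\mathrm d\beta\otimes\mathrm ds)\big],$$
and the bracket has norm at most $2\delta$. We claim that the form
$$Q:=e^{-\varphi}\Hess(e^\varphi)=\Hess\varphi+\mathrm d\varphi^2$$
satisfies $0\leq Q\leq4\g$. The upper bound follows from $6\varepsilon+2+2\delta+(1+3\varepsilon)^2<4$. For the lower bound, write a unit vector as $w=a\,\partial_s+w'$ with $w'\perp\partial_s$. By~\eqref{dphi}, $\varepsilon|a|\leq|\mathrm d\varphi(w)|+2\|w'\|$. Hence $\varepsilon\leq|\mathrm d\varphi(w)|+3\|w'\|$, and by Cauchy--Schwarz
$$\varepsilon^4\leq\big(|\mathrm d\varphi(w)|+3\varepsilon\|w'\|\big)^2\leq10\,\big(\mathrm d\varphi(w)^2+\varepsilon^2\|w'\|^2\big).$$
Therefore $Q(w,w)\geq\mathrm d\varphi(w)^2+\varepsilon^2\|w'\|^2-3\delta\geq0$, as claimed.

We now use the standard facts on warped products~\cite{bo}. The metric $\g+e^{2\varphi}\mathrm dt^2$ is complete. Any tangent plane has an orthonormal basis $(w_1,\ w_2\cos\alpha+e^{-\varphi}\partial_t\sin\alpha)$ with $w_1,w_2$ orthonormal and tangent to $M$, and its curvature is
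$$\kappa_M(w_1,w_2)\cos^2\alpha-Q(w_1,w_1)\sin^2\alpha\in[-4,0].$$
The new Hessian of $s$ is the old one plus $(\partial_s\varphi)\,e^{2\varphi}\mathrm dt^2$. By~\eqref{dphi}, it obeys the required bounds.
\end{proof}

\subsection{Graphs of large girth in Hadamard manifolds}
We use the $\mathbb Z/2$-homology cover of a graph, as in~\cite{ags}. Take a finite connected cubic graph of girth $\geq D$, with edges $e_1,\dots,e_N$ and a base vertex $*$. Identify $\{0,1\}^N$ with its $1$-chains mod $2$, and write $|v-w|$ for the Hamming distance. Let $V$ be the set of chains $v$ whose boundary is $*+\pi(v)$ for some vertex $\pi(v)$. Joining $v$ to $v+e_k$ whenever $e_k$ is incident to $\pi(v)$ defines a cubic graph $\GG$ on $V$.

If $|v-w|<D$, then $v+w$ is a forest with boundary $\pi(v)+\pi(w)$. It is therefore a simple path from $\pi(v)$ to $\pi(w)$, possibly empty. This has three consequences.
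\begin{itemize}
\item[(G1)] If $|v-w|<D$, then some path in $\GG$ from $v$ to $w$ changes once each coordinate in which they differ, and changes no other.
\item[(G2)] If $|v-w|<D$, then at most one neighbor of $v$ is closer to $w$ than $v$ is. The others are farther by $1$.
\item[(G3)] If $v\neq w$ and $\pi(v)=\pi(w)$, then $|v-w|\geq D$.
\end{itemize}

\begin{proposition}\label{embed}
Let $m\geq14$ be an integer, and let $D>m$ be large enough in terms of $m$. There are a Hadamard manifold $X$ with $\kappa_X\geq-1$ and a map $\iota:V\to X$ such that
\begin{itemize}
\item[(i)] $d(\iota(v),\iota(w))\leq26$ if $v,w$ are adjacent in $\GG$;
\item[(ii)] $d(\iota(v),\iota(w))\geq|v-w|$ if $|v-w|\leq m$;
\item[(iii)] $d(\iota(v),\iota(w))\geq\sqrt m$ if $|v-w|\geq m$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $H:=2m^2$, with $\varepsilon$ and $R$ as above. Let $M_0=\R\times\R^N$ carry the metric $\mathrm ds^2+e^{2\varepsilon s}\|\mathrm dq\|^2$. It has curvature $-\varepsilon^2$ and is admissible. For $v,w\in V\subset\R^N$,
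\begin{equation}\label{horo}
d_{M_0}\big((0,v),(0,w)\big)=\tfrac2\varepsilon\,\mathrm{Arcsinh}\big(\tfrac\varepsilon2\sqrt{|v-w|}\big).
\end{equation}
Choose $D$ so large that this exceeds $2R$ when $|v-w|\geq D$.

We construct admissible manifolds $M_k=M_{k-1}\times\R$ for $1\leq k\leq N$, each a warped product over the previous one. The projections $M_k\to M_{k-1}$ will thus be $1$-Lipschitz, and the slices $M_{k-1}\times\{t\}$ isometric to $M_{k-1}$. For $s\in\R$ and $v\in V$, write
$$\iota_k(s,v):=(s,v,12v_1,\dots,12v_k)\in M_k.$$
Pick an endpoint $o_k$ of each edge $e_k$. By (G3) and projection to $M_0$, the points of
$$P_k:=\{\iota_{k-1}(0,v):\pi(v)=o_k\}\subset M_{k-1}$$
have mutual distances $>2R$. We obtain $M_k$ by applying Lemma~\ref{warp} to $(M_{k-1},P_k)$.

\smallskip
\noindent$\bullet$ \emph{Edges remain short.} Let $p,p'$ be adjacent in $\GG$ and differ in coordinate $k$, with $\pi(p)=o_k$. They have the same first $k-1$ coordinates, so
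\begin{equation}\label{edge}
d\big(\iota_{k-1}(s,p),\iota_{k-1}(s,p')\big)\leq e^{\varepsilon s}.
\end{equation}
The $k$-th warping function equals $1$ at $\iota_{k-1}(0,p)$, so $d(\iota_k(0,p),\iota_k(0,p'))\leq1+12$. The remaining coordinates of $p$ and $p'$ agree. Hence
\begin{equation}\label{thirteen}
d\big(\iota_j(0,p),\iota_j(0,p')\big)\leq13\quad\text{for all }0\leq j\leq N.
\end{equation}

\noindent$\bullet$ \emph{Short paths are not shortened.} We prove the following by induction on $\ell\in\{0,\dots,m\}$. If $v,w\in V$ differ in exactly $\ell$ coordinates, all of index $\leq k$, then
\begin{equation}\label{induct}
d\big(\iota_k(s,v),\iota_k(s',w)\big)\geq\ell\quad\text{whenever }|s|,|s'|\leq m(m-\ell).
\end{equation}
The case $\ell=0$ is trivial. For $\ell\geq1$ we may assume, by projecting, that $v_k\neq w_k$. The path given by (G1) changes coordinate $k$ along a single edge $pp'$, with $\pi(p)=o_k$. Exchanging $v$ and $w$ if needed, it visits $v,p,p',w$ in this order. Put $a=|v-p|$ and $b=|p'-w|$, so that $a+b+1=\ell$. Let $\rho$ be the distance in $M_{k-1}$ to the vertical line through $\iota_{k-1}(0,p)$. We claim that
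\begin{equation}\label{rhos}
\rho_1:=\rho(\iota_{k-1}(s,v))\geq a\quad\text{and}\quad\rho_2:=\rho(\iota_{k-1}(s',w))\geq b-2.
\end{equation}
Consider a point $\iota_{k-1}(s'',p)$ of the line. If $|s''-s|\geq m$, its distance to $\iota_{k-1}(s,v)$ is at least $m\geq a$. Otherwise $|s''|\leq m(m-a)$, and the induction hypothesis applies to $v,p$. This bounds $\rho_1$. For $\rho_2$ we argue likewise with $w,p'$, and use~\eqref{edge} with $e^{\varepsilon s''}\leq2$ to pass from $p'$ to $p$.

Suppose that a path of length $<\ell$ joins the two points in~\eqref{induct}. By~\eqref{thirteen}, $\rho_1\leq|s|+13a$. So along the projection of the path to $M_{k-1}$, the first coordinate stays in $[-H,H]$ and $\rho\leq m^2+14m\leq H$. By~\eqref{well}, the warping function is at least $\frac12\cosh\rho$ there. If $t$ is the last coordinate of $M_k$, the map $(\rho,t/2)$ therefore sends our path to a path of length $<\ell$ in
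$$\HH^2=(\R^2,\ \mathrm d\rho^2+\cosh^2\!\rho\ \mathrm d\tau^2).$$
The endpoints have $\rho$-coordinates $\rho_1,\rho_2$, and their $\tau$-coordinates differ by $6$. Their distance $L$ satisfies
$$e^L\geq\cosh L=\cosh\rho_1\cosh\rho_2\cosh6-\sinh\rho_1\sinh\rho_2\geq\frac{\cosh6-1}{4}\,e^{\rho_1+\rho_2}\geq e^{\rho_1+\rho_2+3}.$$
By~\eqref{rhos}, $L\geq a+b+1=\ell$. This contradiction proves~\eqref{induct}.

\smallskip
Let $X$ be $M_N$ with all distances doubled, so that $-1\leq\kappa_X\leq0$, and let $\iota:=\iota_N(0,\cdot)$. Then (i) follows from~\eqref{thirteen} and (ii) from~\eqref{induct}. Finally (iii) follows from~\eqref{horo}, since $\varepsilon\sqrt m/2\leq1$ and $\mathrm{Arcsinh}\,z\geq z/2$ on $[0,1]$.
\end{proof}

\subsection{A map with no good extension}
Given $C\in(0,1)$, let $r:=\lceil(2/C)^{2/3}\rceil\leq3\,C^{-2/3}$. If $r<100$, then $C\geq C^{2/3}/10$, and the trivial bound $\LL_{\HH^2,\HH^2}(C)\geq C$ suffices. So assume $r\geq100$, and apply Proposition~\ref{embed} with $m=r^3$.

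Choose unit vectors $\omega_0,\omega_1\in\R^2$ with $\langle\omega_0,\omega_1\rangle=e^{-1/r^2}$. Set $n=2^N$ and $\psi(v):=\omega_{v_1}\otimes\dots\otimes\omega_{v_N}\in\R^n$. These are unit vectors, and $\|\psi(v)-\psi(w)\|^2=2-2e^{-|v-w|/r^2}$. Hence
\begin{equation}\label{psi}
\min\Big\{1,\frac{|v-w|}{r^2}\Big\}\leq\|\psi(v)-\psi(w)\|^2\leq2\min\Big\{1,\frac{|v-w|}{r^2}\Big\}.
\end{equation}
Let $V'\subset V$ be a maximal subset with mutual Hamming distances $\geq r$. Identify $\R^n$ with $\mathrm T_o\HH^n$ for some point $o$, and define
$$f:\iota(V')\to\HH^n,\qquad f(\iota(v)):=\exp_o\psi(v).$$
On the unit ball, $\exp_o$ is Lipschitz with constant $\sinh1<\sqrt2$. By~\eqref{psi} and (ii), a pair with $r\leq|v-w|\leq m$ is stretched by a factor at most $2/(r\sqrt{|v-w|})\leq2r^{-3/2}$. By~\eqref{psi} and (iii), the other pairs are stretched by at most $2/\sqrt m=2r^{-3/2}$. Thus $\Lip(f)\leq C$.

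Let $F:X\to\HH^n$ be an $L$-Lipschitz extension of $f$, and put $\phi:=\exp_o^{-1}\circ F\circ\iota:V\to\R^n$. As $\exp_o^{-1}$ is $1$-Lipschitz, $\phi$ moves by at most $26L$ along each edge of $\GG$. It agrees with $\psi$ on $V'$. By (G1), each vertex is joined to $V'$ by a path of fewer than $r$ edges, so~\eqref{psi} gives
\begin{equation}\label{close}
\|\phi(v)-\psi(v)\|\leq26Lr+\sqrt{2/r}\quad\text{for all }v\in V.
\end{equation}

Let $(Z_t)$ be the simple random walk on $\GG$, started from the uniform measure, and take $t=r^2<D$. Its transition matrix is symmetric, and each eigenvalue $\mu\in[-1,1]$ satisfies $1-\mu^t\leq t(1-\mu)$. Expanding in eigenvectors yields Ball's inequality~\cite{ba}:
$$\mathbb E\,\|\phi(Z_t)-\phi(Z_0)\|^2\leq t\ \mathbb E\,\|\phi(Z_1)-\phi(Z_0)\|^2\leq(26Lr)^2.$$
On the other hand, $|Z_t-Z_0|\leq t$, and (G2) gives $\mathbb E\,|Z_t-Z_0|\geq t/3$. So by~\eqref{psi},
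$$\mathbb E\,\|\psi(Z_t)-\psi(Z_0)\|^2\geq1/3.$$
Combining these with~\eqref{close} and the triangle inequality in $L^2$, we obtain
$$1/\sqrt3\leq78\,Lr+\sqrt{8/r}.$$
Since $r\geq100$, this forces $L\geq1/(300r)\geq10^{-3}\,C^{2/3}$. Theorem~\ref{small} is proved. \qed

\section{Conclusion}\label{seconc}

Let $\LL(C)$ be the supremum of $\LL_{X,Y}(C)$ over all Hadamard manifolds with $\kappa_X\geq-1\geq\kappa_Y$. Its equivariant counterpart equals $\sqrt C$ on $(0,1]$, by Theorem~\ref{main}. For $\LL$ itself we have shown that
$$\max\{C,\ 10^{-3}C^{2/3}\}\leq\LL(C)\leq\min\{\sqrt C,\ 4C^{2/3}\}.$$
In particular $(1-\LL(C))/(1-C)$ lies in $[\frac12,1]$. So both $\LL(C)$ and $1-\LL(C)$ are known up to universal factors, for all $C\in(0,1)$. We have not determined $\LL$ exactly, and the following remains open.

\begin{question}
What is the largest $\alpha$ such that $\LL(C)\leq C^\alpha$ for all $C\in(0,1)$? By Theorems~\ref{main} and~\ref{small}, it lies in $[\frac12,\frac23]$.
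\end{question}

Proposition~\ref{embed} may have other uses. It provides stationary reversible walks in Hadamard manifolds whose steps have length at most $26$, and whose mean displacement at time $t$ is at least $t/3$ for all $t\leq m$. Hence Hadamard manifolds with $\kappa\geq-1$ do not have Markov type $p$ with a uniform constant, for any $p>1$. Singular CAT(0) spaces without nontrivial Markov type were known from the work of Gromov and Kondo; see~\cite{ko}.

\end{document}
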